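\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\zg}{\zeta_\gamma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{Res}

\title{Symmetric and asymmetric fully localised solitary waves for the full-dispersion Kadomtsev--Petviashvili equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The full-dispersion KP-I equation models gravity-capillary waves with Bond number $\beta>\frac13$. Ehrnstr\"om and Groves showed that it has a solitary wave near each nondegenerate symmetric lump of the KP-I equation, but complete proofs of nondegeneracy were available only for the first two. In this paper we classify the lumps of every order and prove that they are all nondegenerate. The whole family of symmetric waves therefore exists unconditionally, and we give a two-term expansion of each member. We then show that for every $\beta>\frac13$ the full-dispersion equation also has fully localised solitary waves with no centre of symmetry. For $\beta>\frac{25}{63}$ they consist of three lumps at the vertices of a large triangle, whose size we determine.
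\end{abstract}

\section{Introduction}

\subsection{The equations and their solitary waves}

The full-dispersion Kadomtsev--Petviashvili (FDKP) equation of Lannes \cite{La} is
\[
u_t+m(\mathbf D)u_x+2uu_x=0,\qquad
m(\bk)=(1+\beta|\bk|^2)^{\frac12}\Big(\frac{\tanh|\bk|}{|\bk|}\Big)^{\frac12}\Big(1+\frac{2k_2^2}{k_1^2}\Big)^{\frac12},
\]
where $\mathbf D=-\ii(\partial_x,\partial_y)$. We fix $\beta>\frac13$ (strong surface tension) and write $b=\frac12(\beta-\frac13)$. A \emph{fully localised solitary wave} of speed $c$ is a nontrivial solution $u\in H^\infty(\R^2)$ of
\begin{equation}\label{FDKP}
-cu+m(\mathbf D)u+u^2=0 .
\end{equation}
We call a function \emph{symmetric} if it is even in both $x$ and $y$. Substituting
\begin{equation}\label{scaling}
c=1-\eps^2,\qquad u(x,y)=(\mathcal S_\eps\zeta)(x,y):=\eps^2\zeta(\eps b^{-\frac12}x,\eps^2b^{-\frac12}y)
\end{equation}
and formally letting $\eps\to0$, one arrives at the steady KP-I equation
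\begin{equation}\label{KP}
\partial_x^2(-\partial_x^2\zeta+\zeta+\zeta^2)+\partial_y^2\zeta=0 .
\end{equation}

For $k\in\mathbb N$ put $n=\frac12k(k+1)$ and $J=\{1,3,\dots,2k-1\}$. A \emph{lump of order $k$} is a solution $\zeta=-6\partial_x^2\log\tau$ of \eqref{KP} in which $\tau$ is a positive polynomial with leading homogeneous part $(x^2+y^2)^n$. This \emph{lump polynomial} $\tau$ is determined by $\zeta$. The classical lump $\zeta_1^\star$ of Manakov et al.\ \cite{M} has $\tau=x^2+y^2+3$, and lumps of higher order were constructed by Pelinovskii and Stepanyants \cite{PS} and Galkin, Pelinovskii and Stepanyants \cite{GPS} (see also Yang and Yang \cite{YY}). Liu, Wei and Yang \cite{LWYa} proved that every nontrivial smooth, algebraically decaying solution of \eqref{KP} is a lump. They also showed that the symmetric lump $\zeta_k^\star$ of order $k$ is unique if $k(k+1)\le600$, and conjectured that this holds for all $k$ and that the known families contain all lumps. The decaying solutions of the linearised equation
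\begin{equation}\label{lin}
\partial_x^2(-\partial_x^2w+w+2\zeta w)+\partial_y^2w=0
\end{equation}
were determined by Liu and Wei \cite{LW} for $k=1$ and by Liu, Wei and Yang \cite{LWYb} for $k=2$. The latter paper outlines an induction for larger $k$.

Ehrnstr\"om and Groves found a first FDKP solitary wave by variational methods \cite{EG18}. In \cite{EG} they obtained symmetric waves $u=\mathcal S_\eps\zeta_k^\star+o(\eps^2)$ whenever \eqref{lin} with $\zeta=\zeta_k^\star$ has no nontrivial symmetric decaying solution, a property which they assume for $k\ge3$. Our first result proves this property, together with the conjectures in \cite{LWYa}. We write $z=x+\ii y$.

\begin{theorem}\label{thmKP}
Let $k\in\mathbb N$, and let $\gamma_j$ denote the coefficient of $z^{n-j}\bar z^n$ in a lump polynomial of order $k$.
\begin{itemize}
\item[(i)] The map $\tau\mapsto(\gamma_j)_{j\in J}$ is a bijection onto $\C^k$, and its inverse is polynomial in $\re\gamma_j$, $\im\gamma_j$. There is exactly one symmetric lump $\zeta_k^\star$ of order $k$.
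\item[(ii)] For each lump $\zeta$ of order $k$, the $2k$ derivatives of $\zeta$ with respect to $\re\gamma_j$ and $\im\gamma_j$ form a basis for the solutions $w\in L^2(\R^2)$ of \eqref{lin}. If $\zeta=\zeta_k^\star$, the only symmetric such solution is $w=0$.
\end{itemize}
\end{theorem}

It leads to an unconditional and sharper form of the main theorem of \cite{EG}.

\begin{theorem}\label{thmS}
For each $k\in\mathbb N$ and all sufficiently small $\eps>0$, equation \eqref{FDKP} has a symmetric fully localised solitary wave $u_k=\mathcal S_\eps\zeta_k^\eps$ of speed $1-\eps^2$. Its profile $\zeta_k^\eps$ is the only symmetric one in a fixed $H^2$-neighbourhood of $\zeta_k^\star$, and there is a nonzero $\zeta_k'\in H^\infty(\R^2)$ such that
\[
\zeta_k^\eps=\zeta_k^\star+\eps^2\zeta_k'+O(\eps^3)\quad\text{in }C_{\mathrm b}^s(\R^2)\text{ for each }s\in\mathbb N .
\]
In particular $|u_k-\mathcal S_\eps\zeta_k^\star|_\infty$ is of exact order $\eps^4$.
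\end{theorem}

Our main result is that there are further waves outside these families. Let $\zg$, $\gamma\in\C$, be the lump of order two with $(\gamma_1,\gamma_3)=(0,\gamma)$. A \emph{centre of symmetry} of $u$ is a point $z_0$ with $u(z_0+z)=u(z_0-z)$ for all $z$.

\begin{theorem}\label{thmA}
For each $\beta>\frac13$ and all sufficiently small $\eps>0$, equation \eqref{FDKP} has a fully localised solitary wave $u=\mathcal S_\eps\zeta$ of speed $1-\eps^2$ which is even in one variable but has no centre of symmetry. In particular no translate of $u$ is symmetric. One has $|\zeta-\zg|_{H^2}\lesssim\eps^{7/5}$ for some $\gamma=\gamma(\eps)$, and the wave can be chosen as follows.
\begin{itemize}
\item[(i)] If $\beta<\frac{25}{63}$, then $\gamma(\eps)$ remains in a compact subset of $\C\setminus\{0\}$.
\item[(ii)] If $\beta>\frac{25}{63}$, then $u$ is even in $x$ and
\[
\zeta(z)=\sum_{l=0}^2\zeta_1^\star\big(z-\ii R\e^{2\pi\ii l/3}\big)+o(1)
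\]
uniformly over $\R^2$, where
\[
R=(R_\beta+o(1))\eps^{-\frac25},\qquad R_\beta^5=\frac{8192(\beta+1)(63\beta-25)}{15\pi^2(3\beta-1)^2}.
\]
\end{itemize}
\end{theorem}

To our knowledge these are the first FDKP solitary waves which are proved to be asymmetric. For $\beta\le\frac{25}{63}$ our argument does not decide in which variable the wave is even. Theorems \ref{thmKP} and \ref{thmS} are proved in Sections \ref{s2}--\ref{s4}, and Theorem \ref{thmA} in Sections \ref{s5}--\ref{s7}.

\subsection{The method}

We denote Fourier multipliers by their symbols. The scaling \eqref{scaling} converts \eqref{FDKP} into
\begin{equation}\label{FP}
\zeta+K_\eps\zeta^2=0,\qquad K_\eps=\ell_\eps^{-1},\qquad
\ell_\eps(\bk)=1+\eps^{-2}\big(m(\eps b^{-\frac12}k_1,\eps^2b^{-\frac12}k_2)-1\big),
\end{equation}
and \eqref{KP} has the same form with $\ell_0=1+k_1^2+q$, where $q=k_2^2/k_1^2$. Since $K_\eps-K_0$ is uniformly $O(\eps^2)$, we do not need the frequency decomposition used in \cite{EG}. Uniform convergence of multipliers was exploited in this way in one dimension by Friesecke and Pego \cite{FP} and Stefanov and Wright \cite{SW}.

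To prove Theorem \ref{thmKP} we pair a solution $w$ of \eqref{lin} with explicit solutions of the adjoint equation, as in the squared-eigenfunction method of inverse scattering. The result is a system of ordinary differential equations in the Fourier variable, and solving it by residues shows that $w$ is rational. We count the rational solutions by comparing coefficients in $z$ and $\bar z$, as in \cite{LWYa,LWYb}. Giving $\bar z$ three times the weight of $z$ reduces the count to the KdV equation, where we linearise the pole-counting argument of Airault, McKean and Moser \cite{AMM}.

For Theorem \ref{thmA} we make a variational Lyapunov--Schmidt reduction (see Ambrosetti and Badiale \cite{AB}) along the real and imaginary $\gamma$-axes. When $R=|\gamma|^{1/3}$ is large, $\zg$ splits into three classical lumps. On the imaginary axis two of them lie on a line parallel to the $x$-axis, and they interact through the singularity of $m$ at $k_1=0$. Up to a constant, the reduced function is then approximately a combination of $\eps^2R^{-4}$ and $\eps^4R$, and these terms balance when $R$ is of order $\eps^{-2/5}$.

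The persistence of KP lumps has also been studied for the Gross--Pitaevskii equation \cite{LWWY,LWYb} and for the water-wave problem \cite{GW,GLLWY}.

\section{Function spaces and symbols}\label{s2}

We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2=L^2(\R^2)$, $\hat u$ for the unitary Fourier transform, and $\langle z\rangle=(1+|z|^2)^{1/2}$. Any partial derivative of order $a$ is denoted by $\partial^a$. Let $X^s=K_0H^s$, with norm $|\ell_0w|_{H^s}$. Because
\[
K_0=\frac{k_1^2}{k_1^2+k_1^4+k_2^2}\lesssim\langle\bk\rangle^{-1},
\]
we have $X^s\hookrightarrow H^{s+1}$. A lump satisfies $|\partial^a\zeta|\lesssim\langle z\rangle^{-2-a}$, so $w\mapsto K_0(\zeta w)$ is compact on $H^s$. The operator $L=\ell_0+2\zeta$ is self-adjoint in $L^2$ with domain $X^0$ and is Fredholm. Its kernel consists of the $L^2$ solutions of \eqref{lin} and lies in $H^\infty$. Similarly every $H^2$ solution of \eqref{FP} lies in $H^\infty$, because $K_\eps=O(\langle\bk\rangle^{-1/2})$ for fixed $\eps$.

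Write $m=f(|\bk|^2)(1+2q)^{1/2}$. Then $f(t)>1$ for $t>0$ (since $t\coth t<1+\frac13t^2$), $f(t)\to\infty$ as $t\to\infty$, and $f(t)=1+bt+\alpha b^2t^2+O(t^3)$ for $t\ge0$, where
\begin{equation}\label{alpha}
\alpha=\frac1{90b^2}-\frac1{3b}-\frac12,\qquad 1-40\alpha=\frac{3(\beta+1)(63\beta-25)}{(3\beta-1)^2}.
\end{equation}
We also use the bounded symbols
\[
K'=(\tfrac12q^2-2k_2^2-\alpha k_1^4)K_0^2,\qquad \rho_\eps=\rho\Big(\frac{\eps k_2}{k_1}\Big),\quad\text{where }\ \rho(t)=\frac1{1+\sqrt{1+2t^2}}-\frac12 .
\]

\begin{proposition}\label{symbols}
The estimates
\[
|K_\eps-K_0|\lesssim\eps^2,\qquad |K_\eps-K_0-\eps^2K'-\eps^2\rho_\eps|\lesssim\eps^4\langle\bk\rangle^6,\qquad |\rho_\eps v|_\infty\lesssim\eps|v|_{W^{3,1}}
\]
hold for all $\eps\in(0,1)$, $k_1\neq0$ and $v\in W^{3,1}(\R^2)$.
\end{proposition}

\begin{proof}
With $A=\eps^2k_1^2$ and $Q=\eps^2q$ we have $\eps^2(\ell_\eps-1)=f(b^{-1}A(1+Q))(1+2Q)^{1/2}-1$. If $A+Q$ is below a small constant, this is $A+Q+O((A+Q)^2)$, so that $\ell_\eps\gtrsim\ell_0$ and $|\ell_\eps-\ell_0|\lesssim\eps^2\ell_0^2$. Otherwise $\ell_\eps,\ell_0\gtrsim\eps^{-2}$. The first estimate follows.

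Define $p$ and $g$ by $(1+2Q)^{1/2}=1+\eps^2p$ and $f(b^{-1}A(1+Q))=1+\eps^2g$. Then
\[
\ell_\eps=1+p+g+\eps^2gp,\qquad q-p=\eps^2(\tfrac12+\rho_\eps)pq,\qquad g=k_1^2+\eps^2(k_2^2+\alpha k_1^4)+O(\eps^4\langle\bk\rangle^6).
\]
The symbol $\tilde K=(1+k_1^2+p)^{-1}$ satisfies $\tilde K-K_0=\eps^2(\frac12+\rho_\eps)(p\tilde K)(qK_0)=O(\eps^2)$. Both $p\tilde K-qK_0=(1+k_1^2)(K_0-\tilde K)$ and $\rho_\eps(1-q^2K_0^2)$ are $O(\eps^2\langle\bk\rangle^2)$, the latter because $|\rho_\eps|\lesssim\eps^2q$. Up to errors $O(\eps^4\langle\bk\rangle^6)$ we therefore have
\begin{align*}
\tilde K-K_0&=\tfrac12\eps^2q^2K_0^2+\eps^2\rho_\eps,\\
K_\eps-\tilde K&=-(g-k_1^2)\tilde KK_\eps-\eps^2g(p\tilde K)K_\eps=-\eps^2(2k_2^2+\alpha k_1^4)K_0^2,
\end{align*}
which gives the second estimate. For the third, note that $\int|\rho_\eps|\dd k_1\lesssim\eps|k_2|$ and $|\hat v|\lesssim\langle k_2\rangle^{-3}|v|_{W^{3,1}}$.
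\end{proof}

\section{Classification of the lumps}\label{s3}

Let $B(\eta,\tau)=(D_x^4-D_x^2-D_y^2)\,\eta\cdot\tau$, where $D$ is Hirota's bilinear derivative. With $\zeta=-6\partial_x^2\log\tau$ one has
\begin{equation}\label{bil}
\tau^{-2}B(\tau,\tau)=\tfrac13(-\zeta_{xx}+\zeta+\zeta^2)-2(\log\tau)_{yy}.
\end{equation}
For a positive polynomial with leading part $|z|^{2n}$ this expression vanishes at infinity, so \eqref{KP} is equivalent to $B(\tau,\tau)=0$. In that case
\begin{equation}\label{adj}
B(g\tau,\tau)=\tau^2\mathcal Ag,\qquad \mathcal Ag:=g_{xxxx}-(1+2\zeta)g_{xx}-g_{yy}.
\end{equation}
Equation \eqref{lin} reads $\mathcal A^*w=0$, where $\mathcal A^*$ is the formal adjoint, and $\partial_x^2\mathcal A=\mathcal A^*\partial_x^2$.

We begin with a result in one complex variable. It uses the Lenard operator $\mathcal N=\frac14\partial_z^3+U\partial_z+\frac12U'$, which for $U=-2nz^{-2}$ satisfies
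\begin{equation}\label{Len}
\mathcal Nz^{-j-1}=-\tfrac14(j+2)(j-2k+1)(j+2k+3)z^{-j-4}.
\end{equation}

\begin{lemma}\label{KdV}
Let $a_1,\dots,a_n\in\C$ be distinct, and suppose that the Laurent series of $U=-2\sum_i(z-a_i)^{-2}$ at each $a_i$ has no linear term. Let $W\ne0$ be a linear combination of the functions $(z-a_i)^{-2}$ such that $UW'$ has no residues. Then $W$ vanishes at infinity to order exactly $j+1$ for some $j\in J$.
\end{lemma}

\begin{proof}
Let $\mathcal T_i$ be the space of germs $\lambda U+h$ at $a_i$, where $\lambda\in\C$ and $h$ is holomorphic with $h''(a_i)=0$. Let $\mathcal T$ be the space of linear combinations of the $(z-a_i)^{-2}$ whose germs lie in every $\mathcal T_i$. The residue of $U(\lambda U+h)'$ is $-2h''(a_i)$, so $W\in\mathcal T$.

Write $s=z-a_i$ and $U=-2s^{-2}+U_0+U_2s^2+U_3s^3+\cdots$. Then $\mathcal NU=\frac14(U''+3U^2)'$ and
\[
U''+3U^2=6U_0U+\text{const}-6U_3s+O(s^3),
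\]
while
\[
\mathcal N1=\tfrac12U',\quad \mathcal Ns=U_0+O(s^2),\quad \mathcal Ns^3=-\tfrac52+O(s^2),\quad \mathcal Ns^l=O(s^2)\ \ (l\ge4).
\]
Thus $\mathcal N\mathcal T_i\subseteq\partial_z\mathcal T_i$. It follows that $\partial_z^{-1}\mathcal N$ maps $\mathcal T$ into itself, where we take the primitive which vanishes at infinity. By \eqref{Len} this map raises the order of vanishing from $j+1$ to exactly $j+3$ unless $j=2k-1$. If $j\notin J$, the iterates of $W$ would be linearly independent, whereas $\dim\mathcal T\le n$.
\end{proof}

\begin{lemma}\label{alg}
Let $\tau$, $\tilde\tau$ be lump polynomials of order $k$. Let $\eta\ne0$ be a real polynomial whose degree in $x$ is less than $2n$, and suppose that $B(\eta,\tau+\tilde\tau)=0$. Then the coefficient of $z^{n-j}\bar z^n$ in $\eta$ is nonzero for some $j\in J$.
\end{lemma}

\begin{proof}
Let $\eta_{ad}$ be the coefficient of $z^{n+a}\bar z^{n+d}$ in $\eta$, and give it \emph{level} $a+d$ and \emph{weight} $a+3d$. We use the same notation for $\tau$ and $\upsilon=\frac12(\tau+\tilde\tau)$. Since $B=(D_z+D_{\bar z})^4-4D_zD_{\bar z}$, the coefficient of $z^{2n+a-1}\bar z^{2n+d-1}$ in $B(\eta,\upsilon)=0$ yields
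\begin{equation}\label{rec}
ad\,\eta_{ad}=\text{a linear combination of products }\eta_{a'd'}\upsilon_{a''d''},
\end{equation}
in each of which $a'+d'>a+d$ and the sum of the two weights is at least $a+3d$. In the same way $B(\tau,\tau)=0$ expresses $ad\,\tau_{ad}$ through products of two coefficients of $\tau$, both of higher level, with total weight at least $a+3d$.

If $a+d<0\le a+3d$, then $ad\ne0$. Downward induction on the level thus shows that $\tau$ has no terms of positive weight, and that its terms of weight zero depend only on $n$. Their sum is $\bar z^n\Theta(z,\bar z)$, where $\Theta$ is monic of degree $n$ in $z$. The same statements hold for $\tilde\tau$ and $\upsilon$, with the same $\Theta$.

Let $-j$ be the highest level in $\eta$. By \eqref{rec} the terms of this level have $ad=0$. If $j\le0$ their sum is divisible by $|z|^{2n}$, contrary to the bound on the degree in $x$. So $j\ge1$, and $\eta_{-j,0}\ne0$ because $\eta$ is real. A term of $\eta$ with weight greater than $-j$ would have $d>0>a$, and \eqref{rec} applied to such a term of highest level gives a contradiction. The part of $\eta$ with highest weight is therefore $\bar z^nH(z,\bar z)$, where $H$ has leading term $\eta_{-j,0}z^{n-j}$ as a polynomial in $z$.

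Regard $t=\bar z$ as an independent variable. The terms of highest weight in the two bilinear equations show that $D_z^4-4D_zD_t$ annihilates $\Theta\cdot\Theta$ and $H\cdot\Theta$. In terms of $U=2\partial_z^2\log\Theta$ and $g=H/\Theta$,
\[
U_{zz}+3U^2=8(\log\Theta)_{zt},\qquad g_{zzzz}+6Ug_{zz}=4g_{zt}.
\]
Near a generic $t$ the zeros of $\Theta(\cdot,t)$ are holomorphic in $t$ and have constant multiplicities. At a zero of multiplicity $l$ the fourth-order pole in the first equation gives $12l(l-1)=0$, and the residue then shows that $U$ has no linear term. By the second equation $Ug_{zz}$ has no residues. Lemma \ref{KdV} with $W=g_z$ now shows that $j\in J$.
\end{proof}

The next result uses Gram determinants of the type found in \cite{GPS,YY}. We add one row and column to obtain solutions of the adjoint equation.

\begin{proposition}\label{gram}
For each $(\gamma_j)\in\C^k$ there is a lump polynomial $\tau$ with these coefficients, which depends polynomially on $\re\gamma_j$, $\im\gamma_j$. For each $\xi\in\R\setminus\{0\}$ the equation $\mathcal Ag=0$ has solutions
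\[
g_\pm=\e^{\ii\xi x\pm\omega y}\,\frac{P_\pm(x,y;\xi)}{\tau(x,y)},\qquad\omega=|\xi|(1+\xi^2)^{\frac12},
\]
where $P_\pm$ are complex polynomials in $(x,y)$ with leading part $|z|^{2n}$ and coefficients which are smooth in $\xi$.
\end{proposition}

\begin{proof}
We use the Gram solutions of the KP equation \cite[\S3.2]{H}. Let
\[
\mathcal E=(p+p')^{-1}\exp\big((p+p')x+(p^2-p'^2)t_2+(p^3+p'^3)t_3\big),
\]
and let $A_i$ and $A_l'$ be linear combinations of derivatives in $p$ and $p'$ respectively, evaluated at fixed points with $p+p'\neq0$. For any constants $c_{il}$ the function $F=\det(c_{il}+A_iA_l'\mathcal E)$ then satisfies $(D_x^4-4D_xD_{t_3}+3D_{t_2}^2)F\cdot F=0$.

Put $p(s)=3^{-1/2}\sin(s+\frac\pi6)$, $p_0=p(0)$ and $h(s)=\sum_{j\in J}h_js^j$ with $h_j\in\C$. For $1\le i\le k$ let $A_i\phi$ be the coefficient of $s^{2i-1}$ in $\e^{h(s)}\phi(p(s))$, and define $A_i'$ likewise with $\bar h_j$. Multiplying $\phi$ by an even function $e(s)$ multiplies the vector $(A_i\phi)$ by a triangular matrix with diagonal entries $e(0)$. Let $A_0$ and $A_0'$ be evaluation at $\lambda=\frac12(\ii\xi+\varsigma)$ and $\lambda'=\frac12(\ii\xi-\varsigma)$, where $3\varsigma^2=1+\xi^2$. Denote by $F$ and $\tilde F$ the determinants of $(A_iA_l'\mathcal E)$ over $1\le i,l\le k$ and $0\le i,l\le k$.

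The operator $\partial_{t_3}-\frac14\partial_x$ multiplies $\mathcal E$ by $E(p)+E(p')$, where $E(p)=p^3-\frac14p$. Now $E(p(s))=-\cos3s/(12\sqrt3)$ is even and $E(\lambda)+E(\lambda')=0$. Hence $F$ and $\tilde F$ are eigenfunctions of this operator with the same eigenvalue $2kE(p_0)$. We may therefore replace $4D_{t_3}$ by $D_x$ in the bilinear equation for $\tilde F+c_{00}F$. Setting $t_2=\ii\sqrt3y$, $t_3=0$ and varying $c_{00}$, we obtain $B(F,F)=B(\tilde F,F)=0$.

The odd part of $p(s)x+p(s)^2t_2+h(s)$ is
\[
\tfrac12(x+\ii y\cos s)\sin s+h(s)=:\sum_{j\text{ odd}}T_js^j,\qquad T_1=\tfrac12z+h_1.
\]
Define $S_a$ by $\exp\sum T_js^j=\sum_a S_as^a$, and $C_{ad}$ by $(p(s)+p(s'))^{-1}=\sum C_{ad}s^as'^d$. Removing the even parts of the exponents by triangular transformations gives
\[
F=\e^{2kp_0x}\det(SCS^*),\qquad S=(S_{2i-1-a})_{1\le i\le k,\ 0\le a<2k}.
\]
The matrix $C$ is the Gram matrix in $L^2(-\infty,0)$ of the Taylor coefficients of $\e^{p(s)x}$, so it is positive definite. Since $S_0=1$ the matrix $S$ has rank $k$, and so $F>0$.

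Give $x,y$ grade $1$ and $h_j,\bar h_j$ grade $j$. The minor of $S$ with columns $a_1<\dots<a_k$ has grade at most $k^2-\sum a_i\le n$, with equality only for the first $k$ columns. By the Cauchy--Binet formula the part of $\det(SCS^*)$ with highest grade is
\begin{equation}\label{top}
\det(C_{ad})_{a,d<k}\,\big|\theta(\tfrac12z+h_1,h_3,\dots,h_{2k-1})\big|^2,
\end{equation}
where $\theta(T_1,T_3,\dots)$ is the Wronskian of $S_1,S_3,\dots,S_{2k-1}$ with respect to $T_1$. This is the Adler--Moser polynomial \cite{AM,SeW}. It is a nonzero multiple of $T_1^n$ when $T_3=T_5=\dots=0$. It is also a tau function of the KdV hierarchy, so that $W_j=\partial_{T_1}\partial_{T_j}\log\theta$ satisfies $\partial_{T_1}W_{j+2}=\mathcal NW_j$, where $\mathcal N$ acts in $T_1$ and $U=2W_1$.

A constant multiple $\tau$ of $\det(SCS^*)$ is thus a lump polynomial. By \eqref{Len}, $W_j(T_1,0,\dots)\neq0$ for $j\in J$, so $T_1^{n-j}T_j$ occurs in $\theta$. It now follows from \eqref{top} that $\gamma_j$ is a nonzero multiple of $h_j$ plus a polynomial in the $h_l,\bar h_l$ with $l<j$. Hence $(h_j)\mapsto(\gamma_j)$ is a bijection with polynomial inverse.

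The same calculation with $\operatorname{diag}(1,S)$ in place of $S$ shows that $\tilde F/F=\e^{\ii\xi x-\sqrt3\varsigma\xi y}P/\tau$ for a polynomial $P$. By the confluent form of Cauchy's determinant formula, the leading part of $P$ is
\[
\frac1{\ii\xi}\bigg(\frac{(\lambda-p_0)(\lambda'-p_0)}{(\lambda+p_0)(\lambda'+p_0)}\bigg)^{k}|z|^{2n},
\]
which is nonzero since $\lambda,\lambda'\notin\R$. Normalising $P$ and using \eqref{adj}, we obtain $g_\pm$ from the two choices of $\varsigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKP}(i)]
The map is surjective by Proposition \ref{gram}. It is injective by Lemma \ref{alg}, because $B(\tau-\tilde\tau,\tau+\tilde\tau)=0$. The reflections in $y$ and $x$ send $\gamma_j$ to $\bar\gamma_j$ and $-\bar\gamma_j$, so a lump is symmetric precisely when all $\gamma_j$ vanish.
\end{proof}

\section{Nondegeneracy and the symmetric waves}\label{s4}

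In this section $\zeta=-6\partial_x^2\log\tau$ is any lump of order $k$ and $N=2n$. For $y$ outside a finite set, the complex zeros of $\tau(\cdot,y)$ are locally holomorphic in $y$ with constant multiplicities. The fourth-order pole in \eqref{bil} shows, as before, that they are then simple. None of them is real.

\begin{lemma}\label{rational}
Suppose that $w\in\ker L$ and that $\tau(\cdot,y_0)$ has simple zeros $x_1,\dots,x_N$. Then $w(\cdot,y_0)$ is a linear combination of the functions $(x-x_i)^{-3}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a system of ordinary differential equations.} Let $\chi\in C_0^\infty(\R\setminus\{0\})$ and $G=\int\chi(\xi)g_\pm\dd\xi$. This is a Schwartz function of $x$, and by Plancherel's theorem $G(\cdot,y)$ and $G_y(\cdot,y)$ tend to zero in $L^2(\R)$ as $y\to\mp\infty$. Since $\mathcal AG=0$, $\mathcal A^*w=0$ and $w\in H^\infty$, the integral $\int(w_yG-wG_y)\dd x$ is independent of $y$ and therefore zero.

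Now set $y=y_0$ and write $\partial_yg_\pm=\e^{\ii\xi x\pm\omega y}Q_\pm/\tau^2$. As polynomials in $x$, $P_\pm$ and $Q_\pm$ have leading terms $x^N$ and $\pm\omega x^{2N}$. Because $\chi$ is arbitrary, the functions
\[
F_1(\xi)=\int\e^{\ii\xi x}\frac{w_y}\tau\dd x\in H^N(\R),\qquad F_2(\xi)=\int\e^{\ii\xi x}\frac w{\tau^2}\dd x\in H^{2N}(\R)
\]
satisfy the two equations
\begin{equation}\label{ODE}
P_\pm(-\ii\partial_\xi,y_0;\xi)F_1-Q_\pm(-\ii\partial_\xi,y_0;\xi)F_2=0,\qquad\xi\neq0,
\end{equation}
in which the coefficients stand to the left of the derivatives. As $\omega\ne0$, they can be solved for $F_1^{(N)}$ and $F_2^{(2N)}$. Their solution space on each half-line thus has dimension $3N$.

\emph{Step 2: its solutions.} Continue $x_i$ to a zero $x_i(y)$ and put $s=x-x_i(y)$, so that $\zeta=6s^{-2}+O(1)$. Consider all local meromorphic solutions $g=\sum_{l\ge-1}g_l(y)s^l$ of $\mathcal Ag=0$. They include $g_\pm$. The coefficient of $s^{l-4}$ in $\mathcal Ag$ is
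\[
(l+1)l(l-1)(l-6)g_l+\big(\text{a linear combination of }g_{-1},\dots,g_{l-2},\ g_{l-3}',\ g_{l-4}''\big).
\]
Taking $l=2,3$, we see that $g_2$, $g_2'$ and $g_3$ at $y_0$ are linear functions of the seven numbers
\[
g_{-1},\ g_{-1}',\ g_{-1}'',\ g_0,\ g_0',\ g_1,\ g_1'\qquad\text{at }y_0 .
\]
The same is therefore true of $g$ modulo $s^4$ and $g_y$ modulo $s^3$. In the ten-dimensional space of pairs
\[
v_1\in\operatorname{span}\{s^{-4},\dots,s^0\},\qquad v_2\in\operatorname{span}\{s^{-3},\dots,s^1\},
\]
those which satisfy $\res_{x_i}(v_1g-v_2g_y)|_{y=y_0}=0$ for every $g$ consequently form a subspace $\mathcal V_i$ of dimension at least three. The choices $g=y-y_0$ and $g=x(y-y_0)$ show that $v_2$ then has no terms in $s^{-1}$ or $s^{-2}$.

For $(v_1,v_2)\in\mathcal V_i$ the pair $\res_{x_i}\e^{\ii\xi x}(v_1/\tau,v_2/\tau^2)$ solves \eqref{ODE}. It equals $\e^{\ii\xi x_i}$ times a polynomial in $\xi$, and it vanishes only if $v_1/\tau$ and $v_2/\tau^2$ are holomorphic, that is, if $v_1=v_2=0$. Letting $i$ vary we obtain at least $3N$ independent solutions, and hence all of them.

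\emph{Step 3: inversion.} Since $F_2\in L^2(\R)$, only zeros in the upper half-plane contribute to it for $\xi>0$, and only zeros in the lower half-plane for $\xi<0$. By the residue theorem and Fourier inversion, $w/\tau^2$ is the sum over $i$ of the principal parts at $x_i$ of functions $v_2/\tau^2$ with $(v_1,v_2)\in\mathcal V_i$. So $w(\cdot,y_0)$ is rational, with poles only at the $x_i$ and principal parts proportional to $(x-x_i)^{-3}$. It vanishes at infinity because it is square integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKP}(ii)]
Let $w\in\ker L$ be real. By Lemma \ref{rational},
\[
w=g_{xx},\qquad g=\eta/\tau,\qquad\eta=\sum_{a<N}\eta_a(y)x^a
\]
for all but finitely many $y$. The functions $\partial_x^2(x^a/\tau)$, $0\le a<N$, are linearly independent in $L^2(\R)$ and smooth in $y$. The representation therefore holds for all $y$, and the $\eta_a$ are unique, real and smooth. The function $\mathcal Ag$ satisfies $\partial_x^2\mathcal Ag=0$ and tends to zero as $x\to\infty$, so it vanishes.

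For large $x$ write $g=\sum_{l\ge1}G_l(y)x^{-l}$. The corresponding expansion of $\zeta$ has polynomial coefficients, so $\mathcal Ag=0$ expresses $G_l''$ as a combination of $G_1,\dots,G_{l-2}$ with polynomial coefficients. By induction each $G_l$ is a polynomial, and hence so is $\eta$. Since $B(\eta,\tau)=0$, Lemma \ref{alg} shows that the linear map $w\mapsto(\eta_{-j,0})_{j\in J}\in\C^k$ is injective. The derivatives of $\zeta$ with respect to $\re\gamma_j$ and $\im\gamma_j$ lie in $\ker L$ and are mapped to a real basis of $\C^k$, so they form a basis. Finally, if $\tau$ and $w$ are symmetric then so is $\eta$. In that case $\eta_{-j,0}=0$ for odd $j$, and $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
Let $s\ge2$ be an integer and abbreviate $\zeta_k^\star$ to $\zeta^\star$. By Theorem \ref{thmKP}(ii) and the Fredholm alternative, $A=I+2K_0(\zeta^\star\,\cdot)$ is invertible on the symmetric functions in $H^s$. Equation \eqref{FP} for $\zeta^\star+w$ reads
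\[
w=-A^{-1}\big((K_\eps-K_0)(\zeta^\star+w)^2+K_0w^2\big).
\]
Since $H^s$ is an algebra, Proposition \ref{symbols} shows that the right-hand side is a contraction on a fixed small ball for small $\eps$. The fixed point satisfies $|w|_{H^s}\lesssim\eps^2$, and by uniqueness it does not depend on $s$.

Put $\zeta_k'=-A^{-1}K'(\zeta^\star)^2$, which is nonzero because $K'\ne0$ almost everywhere. The function $v=-\eps^2\rho_\eps(\zeta^\star)^2$ lies in $H^s$ and is $O(\eps^3)$ in $C^s_{\mathrm b}$. By Proposition \ref{symbols},
\[
A(w-\eps^2\zeta_k'-v)=-2K_0(\zeta^\star v)+O(\eps^4)=O(\eps^3)\quad\text{in }H^s,
\]
and the expansion follows from Sobolev's embedding theorem.
\end{proof}

\section{Lumps of order two}\label{s5}

The polynomials of the lumps $\zg$ are known explicitly. They are the $h_{A,B}$ of \cite{LWYb} with $\gamma=\frac12(B+\ii A)$, and can be written as
\[
\tau_\gamma=|z^3+2z-3\bar z+\gamma|^2+27|z|^4+162|z|^2-144(z^2+\bar z^2)+1875 .
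\]
Let $\gamma=R^3\e^{3\ii\vartheta}$ with $R$ large, and let $a_1,a_2,a_3$ be the cube roots of $-\gamma$. The first term of $\tau_\gamma$ vanishes at points
\begin{equation}\label{roots}
z_i=a_i-\tfrac23a_i^{-1}+\bar a_ia_i^{-2}+O(R^{-3}).
\end{equation}
Put $\Lambda=\min_i\langle z-z_i\rangle$ and $D_i=\{|z-z_i|\le\frac15R\}$. The formula for $\tau_\gamma$ shows that it is comparable to $\prod_i\langle z-z_i\rangle^2$ and that $|\partial^a\tau_\gamma|\lesssim\Lambda^{-a}\tau_\gamma$. Hence
\begin{equation}\label{decay}
|\partial^a\zg|\lesssim\Lambda^{-2-a}
\end{equation}
uniformly in $R$. Here the derivatives may be taken in $x$, $y$ and $R$.

With $\nu_i=1/z_i$ we have $\tau_\gamma(z_i+Z)=9|z_i|^4T(Z;\nu_i)$, where
\begin{multline*}
T(Z;\nu)=\big|Z+\nu Z^2+\nu^2(\tfrac13Z^3+\tfrac23Z-\bar Z)\big|^2+3|1+\nu Z|^4\\
+18|\nu|^2|1+\nu Z|^2-32\re\big(\bar\nu^2(1+\nu Z)^2\big)+\tfrac{625}3|\nu|^4 .
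\end{multline*}
Writing $Z=x+\ii y$ and $\Xi=-6\partial_x^2\log T$, we thus have $\zg(z_i+Z)=\Xi(Z;\nu_i)$. For small $\nu$ and $|\nu Z|\le\frac14$ one has $T\gtrsim\langle Z\rangle^2$ and $|\partial_Z^a\partial_\nu^dT|\lesssim\langle Z\rangle^{2+d-a}$ (with real derivatives), so that
\begin{equation}\label{Xi}
|\partial_Z^a\partial_\nu^d\Xi|\lesssim\langle Z\rangle^{d-a-2}.
\end{equation}

The next lemma shows that $\Xi$ is, to high order, a classical lump on a constant background. We write $\equiv$ for equality of Taylor series in $(\nu,\bar\nu)$ modulo the ideal generated by $\nu^3$ and $\bar\nu^3$, and set
\[
\sigma=\nu^2+\bar\nu^2,\qquad\mu=|\nu|^2,\qquad V=2\sigma-4\mu^2,\qquad\kappa=1+2V .
\]
Note that $\sigma^2\equiv2\mu^2$ and $\sigma\mu\equiv\mu^3\equiv0$.

\begin{lemma}\label{local}
One has $\Xi\equiv V+\varphi$, where $\varphi(Z;\nu)=\kappa\zeta_1^\star(\kappa^{\frac12}(x-x_0),\kappa(y-y_0))$ and $x_0,y_0=O(|\nu|)$ are real-analytic functions of $\nu$.
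\end{lemma}

\begin{proof}
Let $e=1+\nu Z+\frac13\nu^2Z^2$. Using $(1+\nu Z)^2\equiv e(1+\nu Z-\frac13\nu^2Z^2)$, $\nu(1+\nu Z)\equiv\nu e$ and $\nu^2\equiv\nu^2e$, we find that
\begin{align*}
T/|e|^2&\equiv\big|Z+\nu^2(\tfrac23Z-\bar Z)\big|^2+3\big|1-\tfrac{16}3\nu^2+\nu Z-\tfrac13\nu^2Z^2\big|^2+18\mu+123\mu^2\\
&\equiv(1+\varpi)Q,
\end{align*}
where $\varpi=-\mu(\nu Z+\bar\nu\bar Z)+\frac13\mu^2|Z|^2$ and
\begin{gather*}
Q=A_1x^2+A_2y^2+(\nu+\bar\nu)(3-13\mu)x+\ii(\nu-\bar\nu)(3+19\mu)y+3-16\sigma+18\mu+\tfrac{625}3\mu^2,\\
A_1=1-\tfrac43\sigma+3\mu+\tfrac{142}9\mu^2,\qquad A_2=1+\tfrac83\sigma+3\mu-\tfrac{26}9\mu^2\equiv\kappa A_1 .
\end{gather*}
At its minimum point $(x_0,y_0)$ we have $Q\equiv3-16\sigma+9\mu+\frac{598}3\mu^2\equiv3A_1/\kappa$. Thus $Q\equiv A_1((x-x_0)^2+\kappa(y-y_0)^2+3/\kappa)$ and $-6\partial_x^2\log Q\equiv\varphi$. Finally $\log e\equiv\nu Z-\frac16\nu^2Z^2$ and $\log(1+\varpi)\equiv\varpi$, so the remaining factors contribute $2\sigma-4\mu^2$.
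\end{proof}

Let $V_i=V(\nu_i)$ and $\varphi_i=\varphi(\cdot-z_i;\nu_i)$. The function $\varphi_i$ is even about a point $\tilde z_i=a_i+O(R^{-1})$ and satisfies $(\ell_0+2V_i)\varphi_i+\varphi_i^2=0$. By Lemma \ref{local}, \eqref{Xi} and Taylor's theorem,
\begin{equation}\label{near}
|\partial^a(\zg-V_i-\varphi_i)|\lesssim R^{-3}\Lambda\quad\text{in }D_i .
\end{equation}

\begin{lemma}\label{Mel}
The function $M(\gamma)=\langle\zg^2,K'\zg^2\rangle$ is continuous on $\C$, and there is a constant $M_\infty$ such that
\[
M(\gamma)=M_\infty+192\pi\big(9-(20\alpha+4)(1-\cos6\vartheta)\big)R^{-4}+O(R^{-5}).
\]
The coefficient of $R^{-4}$ is thus $1728\pi$ for real $\gamma$ and $192\pi(1-40\alpha)$ for imaginary $\gamma$.
\end{lemma}

\begin{proof}
The map $\gamma\mapsto\zg\in X^0$ is smooth, and its values are critical points of $\mathcal H(\zeta)=\frac12\langle\zeta,\ell_0\zeta\rangle+\frac13\int\zeta^3$. Hence $\mathcal H(\zg)$ is constant. The Pohozaev identities for \eqref{KP} \cite{dBS} state that $\int\zeta^2=3\mathcal H$, $\int\zeta_x^2=2\mathcal H$ and $\langle\zeta,q\zeta\rangle=\mathcal H$, so these quantities are constant too. Since $\ell_0\zg=-\zg^2$ and
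\[
\tfrac12q^2-2k_2^2-\alpha k_1^4=\tfrac12\ell_0^2-3k_1^2\ell_0+(\tfrac52-\alpha)k_1^4+(3k_1^2-\ell_0+\tfrac12),
\]
we obtain
\[
M(\gamma)=\text{const}+\int\mathcal D(\zg),\qquad\mathcal D(\zeta)=\tfrac12\zeta^4+6\zeta\zeta_x^2+(\tfrac52-\alpha)\zeta_{xx}^2 .
\]

By \eqref{decay} the complement of the discs $D_i$ contributes $O(R^{-6})$. In $D_i$ we expand $\mathcal D(\Xi)$ to fourth order in $\nu$, noting that $|\partial_\nu^d\mathcal D(\Xi)|\lesssim\langle Z\rangle^{d-8}$ by \eqref{Xi}. The remainder contributes $O(R^{-5})$, and extending the other integrals to $\R^2$ costs $O(R^{-6})$. Therefore $\int\mathcal D(\zg)=\sum_iP(\nu_i)+O(R^{-5})$, where $P$ is a polynomial in $\nu,\bar\nu$ of degree at most four. It is even because $T(-Z;-\nu)=T(Z;\nu)$.

For $\zeta=\zeta_1^\star=-12(3-x^2+y^2)(3+x^2+y^2)^{-2}$, direct integration gives
\begin{gather*}
\int\zeta^2=24\pi,\qquad\int\zeta^3=-48\pi,\qquad\int\zeta^4=\tfrac{672}5\pi,\\
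\int\zeta_x^2=16\pi,\qquad\int\zeta\zeta_x^2=-\tfrac{128}5\pi,\qquad\int\zeta_{xx}^2=32\pi .
\end{gather*}
Using Lemma \ref{local} and the relations $V^2\equiv8\mu^2$, $V^3\equiv0$, we deduce that
\begin{align*}
P&\equiv-32\pi(\alpha+\tfrac15)\kappa^{\frac52}+(-96\pi+96\pi)V\kappa^{\frac32}+72\pi V^2\\
&\equiv\text{const}-320\pi(\alpha+\tfrac15)(\sigma+4\mu^2)+576\pi\mu^2 .
\end{align*}
This determines $P$ up to multiples of $\nu^4$, $\nu^3\bar\nu$ and their conjugates. By \eqref{roots} the sums of these monomials over $i$ are $O(R^{-6})$, while $\sum_i\sigma(\nu_i)=-12R^{-4}\cos6\vartheta+O(R^{-6})$ and $\sum_i|\nu_i|^4=3R^{-4}+O(R^{-6})$. The expansion follows.
\end{proof}

In the remaining two lemmas $\gamma=\ii R^3$, so that $a_1=\ii R$ and $a_{2,3}=\frac12R(\pm\sqrt3-\ii)$. We let $L=\ell_0+2\zg$ act on functions which are even in $x$, where its kernel is spanned by $\partial_R\zg$ and $\partial_y\zg$. The small eigenvalues of $L$ were analysed in \cite{LWYb}; we prove the version which we need. Let $\mathcal X$ be the span of
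\[
\chi_1=\partial_y\varphi_1,\qquad\chi_2=\partial_y(\varphi_2+\varphi_3),\qquad\chi_3=\partial_x(\varphi_2-\varphi_3).
\]

\begin{lemma}\label{spec}
There is $\delta>0$ such that, for large $R$, the spectrum of $L$ in $(-\delta,\delta)$ consists of $0$ and one simple eigenvalue $\lambda$ with $|\lambda|\gtrsim R^{-4}$. Its normalised eigenfunction $\psi$ is at $L^2$-distance $O(R^{-3})$ from $\mathcal X$.
\end{lemma}

\begin{proof}
We first claim that $|Lw|_{L^2}\ge\delta|w|_{L^2}$ for $w\perp\mathcal X$. Otherwise there are $R_l\to\infty$ and normalised $w_l\perp\mathcal X$ with $Lw_l\to0$. They are bounded in $X^0\hookrightarrow H^1$ and, being even in $x$, are orthogonal to every $\nabla\varphi_i$. Any weak limit of $w_l(\cdot+\tilde z_i)$ solves \eqref{lin} for $\zeta_1^\star$ and is orthogonal to $\nabla\zeta_1^\star$, so it is zero. By Rellich's theorem and \eqref{decay}, $\zg w_l\to0$ in $L^2$. Then $\ell_0w_l\to0$, which contradicts $\ell_0\ge1$.

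For first derivatives $\partial$, the estimates \eqref{decay} and \eqref{near} give
\begin{equation}\label{Lchi}
L\partial\varphi_i=2(\zg-V_i-\varphi_i)\partial\varphi_i=O(R^{-3})\quad\text{in }L^2 .
\end{equation}
The spectral projection $\Pi'$ for $(-\delta,\delta)$ thus has rank three, and
\[
|\chi_i-\Pi'\chi_i|_{L^2}\lesssim R^{-3},\qquad\langle L\chi_1,\chi_2\rangle=\langle L\Pi'\chi_1,\Pi'\chi_2\rangle+O(R^{-6}).
\]
Since $\ker L$ is two-dimensional, it remains to show that $|\langle L\chi_1,\chi_2\rangle|\gtrsim R^{-4}$. By symmetry this inner product equals $4\int(\zg-V_1-\varphi_1)\partial_y\varphi_1\partial_y\varphi_2$. The complement of $D_2$ contributes $O(R^{-6}\log R)$, and in $D_2$ the first factor is $\varphi_2+O(R^{-2})$. Integrating by parts, and using the far field $12\re z^{-2}$ of $\zeta_1^\star$, we find that
\[
\langle L\chi_1,\chi_2\rangle=-2\int_{D_2}\varphi_2^2\,\partial_y^2\varphi_1+O(R^{-5})=(-192\pi+o(1))R^{-4}.\qedhere
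\]
\end{proof}

\begin{lemma}\label{force}
One has $|\int\psi^3|\lesssim R^{-3}$ and $|\langle\zg\psi,K'\zg^2\rangle|\lesssim R^{-5/2}$.
\end{lemma}

\begin{proof}
The function $\psi$ is bounded in $H^1$, so in both expressions it may be replaced by a bounded element of $\mathcal X$ with error $O(R^{-3})$. Such an element is a sum of three functions, each of which is odd about $\tilde z_i$ and is $O(\langle z-\tilde z_i\rangle^{-3})$. This gives the first estimate.

The symbol $K'$ is even, with $|\partial^aK'|\lesssim|\bk|^{-a}$ for $|\bk|\le1$ and $|\partial^aK'|\lesssim|\bk|^{-a/2}$ for $|\bk|\ge1$. A dyadic decomposition shows that its convolution kernel is smooth for $|z|\ge1$, with gradient $O(|z|^{-3})$. Let $D'\subset D''$ be the discs about $\tilde z_i$ of radii $R/20$ and $R/10$. By \eqref{Lchi} we may replace $\zg\partial\varphi_i$ by $v=\mathbf 1_{D'}(V_i+\varphi_i)\partial\varphi_i$, which is odd about $\tilde z_i$ and is $O(\Lambda^{-5})$. By \eqref{near},
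\[
\zg^2=\mathbf 1_{D''}(V_i+\varphi_i)^2+(1-\mathbf 1_{D''})\zg^2+O(R^{-3}\log R)\quad\text{in }L^2 .
\]
The first term is even about $\tilde z_i$ and contributes nothing. The second is bounded in $L^1$, so its image under $K'$ has gradient $O(R^{-3})$ on $D'$. As $\int v=0$, its contribution is $O(R^{-3})$.
\end{proof}

\section{Reduction}\label{s6}

Fix $R_1,R_2>0$. We treat two cases together:
\begin{itemize}
\item[(A)] $\gamma=R^3$ with $R_1\le R\le R_2$; all functions are even in $y$, and $\partial=\partial_x$;
\item[(B)] $\gamma=\ii R^3$ with $R_1\le R\le R_2\eps^{-2/5}$; all functions are even in $x$, and $\partial=\partial_y$.
\end{itemize}
All estimates are uniform in $R$. The kernel of $L=\ell_0+2\zg$ is spanned by $e_1=\partial_R\zg$ and $e_2=\partial\zg$, and we denote the orthogonal projection onto it by $\Pi$. By \eqref{decay} the functions $e_l$, $\partial e_l$ and $\partial_Re_l$ are bounded in $L^2$. The Gram matrix of $e_1,e_2$ is uniformly positive definite, because as $R\to\infty$ their translates by $z_i$ converge locally to $-(a_i/R)\cdot\nabla\zeta_1^\star$ and $\partial\zeta_1^\star$.

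In case (B) with $R$ above a large fixed threshold let $\psi$ be as in Lemma \ref{spec}, and otherwise put $\psi=0$. We equip $X^2$ and $H^2$ with the norms
\[
\|v\|=R^{-\frac32}|\langle v,\psi\rangle|+|v-\langle v,\psi\rangle\psi|_{X^2},\qquad
\|g\|_*=R^{\frac52}|\langle g,\psi\rangle|+|g|_{H^2}.
\]
Since $X^2\hookrightarrow H^3$, interpolation gives $|v|_{X^2}\lesssim|Lv|_{H^2}+|v|_{L^2}$. Together with Lemma \ref{spec} (and continuity for bounded $R$) this yields
\begin{equation}\label{inv}
\|L^{-1}(1-\Pi)g\|\lesssim\|g\|_*,\qquad|v|_{X^2}\lesssim R^{\frac32}\|v\|,\qquad|\langle g,v\rangle|\lesssim\|g\|_*\|v\|,
\end{equation}
where $L^{-1}$ takes values in $(\ker L)^\perp$.

Write $\Delta_\eps=K_\eps-K_0$, and for $v\in X^2$ define
\[
\phi=\zg^2-\ell_0v,\qquad r(v)=-\Delta_\eps\phi,\qquad\zeta=-K_\eps\phi=\zg+v+r(v).
\]
The function $\zeta$ solves \eqref{FP} if $\zeta^2=\phi$, and
\[
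\zeta^2-\phi=Lv+\mathcal F(v),\qquad\mathcal F(v)=2\zg r(v)+(v+r(v))^2 .
\]

\begin{lemma}\label{LS}
For small $\eps$ there is $v\in X^2$, depending smoothly on $R$, such that
\[
\zeta^2-\phi\in\ker L,\qquad\zeta-\zg\perp\ker L,\qquad\|v\|+\|\mathcal F(v)\|_*\lesssim\eps^2 .
\]
In particular $|v|_{X^2}+|\zeta-\zg|_{H^2}\lesssim\eps^2R^{3/2}\lesssim\eps^{7/5}$.
\end{lemma}

\begin{proof}
The first two conditions are equivalent to
\begin{equation}\label{fix}
v=-L^{-1}(1-\Pi)\mathcal F(v)-\Pi r(v).
\end{equation}
We have $|r(0)|_{H^2}\lesssim\eps^2$. Since $\eps\lesssim R^{-5/2}$, Proposition \ref{symbols} and Lemma \ref{force} give
\[
|\langle\zg r(0),\psi\rangle|\lesssim\eps^2R^{-\frac52}+\eps^3+\eps^4\lesssim\eps^2R^{-\frac52}.
\]
Hence $\|\zg r(0)\|_*+\|\mathcal F(0)\|_*\lesssim\eps^2$.

Let $v,\tilde v$ lie in the ball $\|\cdot\|\le C\eps^2$ and put $d=\|v-\tilde v\|$. Then $|r(v)-r(\tilde v)|_{H^2}\lesssim\eps^2R^{3/2}d$. Writing $v+r(v)=t\psi+w$ with $t=\langle v,\psi\rangle$, and similarly for $\tilde v$, we have
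\[
|t|\lesssim\eps^2R^{\frac32},\qquad|w|_{H^2}\lesssim\eps^2,\qquad|t-\tilde t|\le R^{\frac32}d,\qquad|w-\tilde w|_{H^2}\lesssim d .
\]
It follows that
\[
|\mathcal F(v)-\mathcal F(\tilde v)|_{H^2}\lesssim\eps^2R^3d,\qquad
|\langle\mathcal F(v)-\mathcal F(\tilde v),\psi\rangle|\lesssim\eps^2\Big(R^{\frac32}+R^3\Big|\int\psi^3\Big|\Big)d .
\]
By Lemma \ref{force} we conclude that $\|\mathcal F(v)-\mathcal F(\tilde v)\|_*\lesssim\eps^2R^4d\lesssim\eps^{2/5}d$. For each sufficiently large $C$ and small $\eps$, the right-hand side of \eqref{fix} is therefore a contraction of the ball. Equation \eqref{fix} depends smoothly on $R$, so uniqueness and the implicit-function theorem show that its solution does too.
\end{proof}

With $\phi$ as in Lemma \ref{LS}, we define the reduced function
\[
j_\eps(R)=2\mathcal H(\zg)-2\mathcal J_\eps(\phi),\qquad\mathcal J_\eps(\phi)=\tfrac12\langle\phi,K_\eps\phi\rangle-\tfrac13\int(K_\eps\phi)^3,
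\]
and recall that $\mathcal H(\zg)$ is constant.

\begin{proposition}\label{reduced}
If $j_\eps'(R)=0$, then $\zeta$ solves \eqref{FP}. Moreover
\[
j_\eps(R)=\eps^2M(\gamma)+\eps^2\langle\zg^2,\rho_\eps\zg^2\rangle+O(\eps^4)=\eps^2M(\gamma)+O(\eps^3).
\]
\end{proposition}

\begin{proof}
Let $e=\zeta^2-\phi\in\ker L$. Then $j_\eps'(R)=-2\langle e,\partial_R\zeta\rangle$, and $\langle e,\partial\zeta\rangle=\int\zeta^2\partial\zeta+\langle\phi,K_\eps\partial\phi\rangle=0$. Since $w=\zeta-\zg$ is orthogonal to $e_l$ for every $R$, both $\langle e_l,\partial_Rw\rangle=-\langle\partial_Re_l,w\rangle$ and $\langle e_l,\partial w\rangle$ are $O(\eps^{7/5})$. The matrix of inner products of $e_1,e_2$ with $\partial_R\zeta,\partial\zeta$ is thus a small perturbation of their Gram matrix. Hence $e=0$ at a critical point.

Next, $\mathcal J_\eps(\phi)=\frac12\langle\zg+v,\ell_0(\zg+v)\rangle+\frac12\langle\phi,\Delta_\eps\phi\rangle+\frac13\int(\zg+v+r(v))^3$. Expanding this expression gives
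\[
\mathcal J_\eps(\phi)=\mathcal H(\zg)-\tfrac12\langle\zg^2,\Delta_\eps\zg^2\rangle+\tfrac12\langle Lv,v\rangle+2\langle\zg r(0),v\rangle+O\big(\eps^4+\eps^2|v|_{X^2}^2+|v|_{X^2}^3\big).
\]
The last three terms are $O(\eps^4)$, by \eqref{inv}, Lemma \ref{LS} and the identity $Lv=-(1-\Pi)\mathcal F(v)$. Proposition \ref{symbols} completes the proof.
\end{proof}

\section{Solution of the reduced problem}\label{s7}

It remains to find a critical point of $j_\eps$. We first compute the contribution of $\rho_\eps$ for widely separated lumps.

\begin{lemma}\label{far}
In case (B) there is a constant $C_0$ such that
\[
j_\eps(\eps^{-\frac25}t)=M_\infty\eps^2+C_0\eps^3+\eps^{\frac{18}5}\big(192\pi(1-40\alpha)t^{-4}+\tfrac{135}{32}\pi^3t+o(1)\big)
\]
as $\eps\to0$, uniformly over $t$ in compact subsets of $(0,R_2]$.
\end{lemma}

\begin{proof}
Let $R=\eps^{-2/5}t$ and $\Phi=(\zeta_1^\star)^2$. By \eqref{decay} and \eqref{near}, the function $\zg^2-\sum_i\Phi(\cdot-\tilde z_i)$ is $O(R^{-2}\log R)$ in $W^{3,1}$. Proposition \ref{symbols} therefore gives
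\[
\langle\zg^2,\rho_\eps\zg^2\rangle=\sum_{i,l}I(\tilde z_i-\tilde z_l)+o(\eps^{\frac85}),\qquad I(\mathbf d)=\int\rho_\eps|\hat\Phi|^2\cos(\bk\cdot\mathbf d)\dd\bk .
\]
Put $\Psi(k_2)=|\hat\Phi(0,k_2)|^2$. Since $\langle x\rangle\partial_y^a\Phi\in L^1$ for every $a$, we have $\big||\hat\Phi|^2-\Psi\big|\lesssim\min(1,|k_1|)\langle k_2\rangle^{-4}$. As $|\rho_\eps|\lesssim\min(1,\eps^2q)$, replacing $|\hat\Phi|^2$ by $\Psi$ changes $I$ by $O(\eps^2|\log\eps|)$.

The integral over $k_1$ can now be carried out:
\[
\int\rho_\eps\cos(k_1d_1)\dd k_1=\eps|k_2|\,\Gamma(\eps k_2d_1),\qquad\Gamma(s)=\int\rho(1/\xi)\cos(s\xi)\dd\xi .
\]
Because $\rho(1/\xi)=-\frac14(1+\xi^2)^{-1}+O(\langle\xi\rangle^{-4})$, we have $\Gamma(s)=\Gamma(0)+\frac\pi4|s|+O(s^2)$. For $|\mathbf d|\lesssim R$ it follows that
\[
I(\mathbf d)=\int\big(\eps\Gamma(0)|k_2|+\tfrac\pi4\eps^2|d_1|k_2^2\big)\Psi(k_2)\cos(k_2d_2)\dd k_2+o(\eps^{\frac85}).
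\]
Here $\Psi=\frac1{2\pi}|\hat h|^2$, where $h(y)=\int\Phi\dd x=36\pi(y^2+3)^{-3/2}$. In particular $(|k_2|\Psi)''$ is a finite measure, and
\[
\int k_2^2\Psi\dd k_2=\frac1{2\pi}\int(h')^2\dd y=\frac{135\pi^2}{16\sqrt3}.
\]

If exactly one of $i,l$ equals $1$, then $|d_2|\gtrsim R$. The first part of the integral is then $O(\eps R^{-2})$ after two integrations by parts, and the second is $o(\eps^2R)$ by the Riemann--Lebesgue lemma. Both are $o(\eps^{8/5})$. For the other five pairs $d_2=0$, since $\tilde z_2$ and $\tilde z_3$ are mirror images. Three of them have $d_1=0$ and two have $|d_1|=\sqrt3R+o(1)$. Altogether
\[
\langle\zg^2,\rho_\eps\zg^2\rangle=C_0\eps+\tfrac{135}{32}\pi^3\eps^2R+o(\eps^{\frac85}),\qquad C_0=5\Gamma(0)\int|k_2|\Psi\dd k_2 .
\]
The result follows from Proposition \ref{reduced} and Lemma \ref{Mel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose first that $\beta>\frac{25}{63}$, so that $1-40\alpha>0$ by \eqref{alpha}. The function $192\pi(1-40\alpha)t^{-4}+\frac{135}{32}\pi^3t$ has a strict global minimum on $(0,\infty)$ at
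\[
t^5=\frac{8192(1-40\alpha)}{45\pi^2}=R_\beta^5 .
\]
We use case (B) with $R_2=2R_\beta$. By Lemma \ref{far}, $j_\eps$ has a local minimum at some $R=(R_\beta+o(1))\eps^{-2/5}$.

Now suppose that $\beta\le\frac{25}{63}$. There are three possibilities.
\begin{itemize}
\item[(a)] $M(0)\le M_\infty$. By Lemma \ref{Mel}, $M(R^3)$ tends to $M_\infty$ from above. There is thus an interval $[R_1,R_2]\subset(0,\infty)$ on which its maximum exceeds its values at both endpoints. By Proposition \ref{reduced} the same is true of $j_\eps$ in case (A) for small $\eps$.
\item[(b)] $M(0)>M_\infty$ and $\beta<\frac{25}{63}$. Then $M(\ii R^3)$ tends to $M_\infty$ from below. In the same way $j_\eps$ has, in case (B), an interior minimum on a fixed compact subinterval of $(0,\infty)$.
\item[(c)] $M(0)>M_\infty$ and $\beta=\frac{25}{63}$. We use case (B) with $R_2=2$ and $R_1$ so small that $M(\ii R_1^3)>M_\infty$. Then $j_\eps(\eps^{-2/5})<j_\eps(R_1)$ by Proposition \ref{reduced}, and $j_\eps(\eps^{-2/5})<j_\eps(2\eps^{-2/5})$ by Lemma \ref{far}. Again $j_\eps$ has an interior minimum.
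\end{itemize}

In every case $j_\eps$ has a critical point $R\ge R_1$. Proposition \ref{reduced} and Lemma \ref{LS} yield a solution $\zeta\in H^\infty$ of \eqref{FP} which is even in one variable and satisfies $|\zeta-\zg|_{H^2}\lesssim\eps^{7/5}$. Statement (i) follows from (a) and (b), and the formula for $\zeta$ in (ii) follows from \eqref{decay} and \eqref{near}.

Finally, suppose that $\zeta$ has a centre of symmetry along a sequence $\eps\to0$. If $R\to\infty$ along a subsequence, the set $\{\zeta\le-3\}$ contains $a_1,a_2,a_3$ and lies within a bounded distance of them. It cannot be invariant under a point reflection, because the $a_i$ form an equilateral triangle of side $\sqrt3R$. If $R$ is bounded then so are the centres, and in the limit some $\zg$ with $\gamma\ne0$ has a centre $z_0$. The polynomial $\tau_\gamma(z_0+\cdot)$ then has no terms of odd degree. Its coefficient of $z^2\bar z^3$ is $3z_0$, so $z_0=0$, and its coefficient of $\bar z^3$ is then $\gamma\neq0$. This contradiction shows that $\zeta$, and hence $u=\mathcal S_\eps\zeta$, has no centre of symmetry for small $\eps$.
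\end{proof}

\end{document}
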